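\documentclass[11pt]{article}

\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\1}{\mathbf 1}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Deq}{D^{\mathrm{EQ}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Equality Protocols and the Factorization Norm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that an $n\times n$ Boolean matrix with factorization norm $\gamma$ can be evaluated by a deterministic protocol making $O(\gamma\log^{10}(2\gamma)(\log\log n)^2)$ equality tests. The known decomposition theorems for idempotent Schur multipliers give $2^{O(\gamma^4)}$ tests, for every $n$. Our dependence on $\gamma$ is optimal up to logarithmic factors. Some dependence on $n$ is necessary, since for very large $n$ one may need $\gamma^2$ tests. As a consequence, idempotent Schur multipliers split into contractive idempotents without cancellation, with an exponent nearly linear in $\gamma$. The main tool is a rigidity theorem for subgaussian random vectors with nonnegative inner product. We also obtain a linear exponent in the non-abelian idempotent theorem for functions of low rank.
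\end{abstract}

\section{Introduction}

\subsection{A quantitative problem about equality tests}

A $0/1$ matrix $B$ on $X\times Y$ is an \emph{equality kernel}, or is \emph{blocky}, if there are labellings $\phi$ of the rows and $\psi$ of the columns such that $B(x,y)=1$ exactly when $\phi(x)=\psi(y)$. These matrices are the contractive idempotent Schur multipliers \cite{Liv}. The Schur multiplier norm of a real matrix $A$ equals its \emph{factorization norm}
$$
\|A\|_{\gamma_2}=\min\Big\{\max_x\|u_x\|\cdot\max_y\|v_y\| : A(x,y)=\ip{u_x}{v_y}\Big\}.
$$

Hambardzumyan, Hatami and Hatami \cite{HHH} conjectured that a Boolean matrix of bounded factorization norm can be evaluated with boundedly many equality tests. Beke, Goh, Hatami, Jaffe and Naylor \cite{BGHJN} proved this, building on \cite{GH}, by writing such a matrix as a signed sum of equality kernels. Carenini \cite{Car} reduced the number of terms to $2^{O(\gamma^4)}$ for norm $\gamma$, and made the decomposition equivariant, which gives the same bound in the idempotent theorem for every locally compact group. Testing each term evaluates the matrix with $2^{O(\gamma^4)}$ tests. The purpose of this paper is to find the true dependence on $\gamma$.

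The proofs in \cite{GH,BGHJN,Car} shrink the set of columns until every row is nearly constant on it. This can take $\gamma^2$ rounds, as one sees from the matrix whose columns are all the $0/1$ vectors of length $\gamma^2$. In that example, however, it is cheap to specify the \emph{row}. We show that one of the two sides always makes progress at a nearly constant price.

\subsection{Equality protocols and the main theorem}

\begin{definition}[Equality protocol]
Alice holds a row $x$ and Bob holds a column $y$. In each round, each player submits a string depending on their own input and on the previous answers, and both are told whether the two strings are equal. The protocol \emph{computes} $A$ if the answers determine $A(x,y)$. We write $\Deq(A)$ for the least number of rounds in such a protocol.
\end{definition}

\begin{theorem}[Nearly linear equality protocols]
\label{thm:main}
There is an absolute constant $C$ such that, for all $\gamma\ge1$ and $n\ge16$, every $n\times n$ Boolean matrix $A$ with $\|A\|_{\gamma_2}\le\gamma$ satisfies
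$$
\Deq(A)\le C\gamma\log^{10}(2\gamma)\,(\log\log n)^2 .
$$
\end{theorem}

Both the factor $\gamma$ and the appearance of $n$ are forced.

\begin{proposition}[Lower bounds]
\label{prop:lower}
Let $m\ge3$ be an integer.
\begin{enumerate}[label=(\alph*)]
\item There is an $n\times n$ Boolean matrix $A$ with $\log\log n=O(\log m)$, $\|A\|_{\gamma_2}\le m$ and $\Deq(A)=\Omega(m/\log m)$.
\item There is a finite Boolean matrix $A$ with $\|A\|_{\gamma_2}\le m$ and $\Deq(A)\ge m^2$.
\end{enumerate}
\end{proposition}

Part (a) comes from a theorem of Chattopadhyay, Mande and Sherif \cite{CMS}. Thus the worst-case number of tests is $\gamma^{1+o(1)}$ whenever $2^{\gamma^2}\le n\le\exp\exp(\gamma^{o(1)})$. By part (b), no bound independent of $n$ can be smaller than $\gamma^2$.

\subsection{Matrices: decompositions without signs}

\begin{corollary}[Orthogonal contractive idempotents]
\label{cor:partition}
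Under the hypotheses of Theorem~\ref{thm:main}, one can write $A=B_1+\dots+B_L$, where the $B_i$ are blocky matrices with disjoint supports and
$$
L\le\exp\big(C\gamma\log^{10}(2\gamma)(\log\log n)^3\big).
$$
\end{corollary}

In the algebra of Schur multipliers, the $B_i$ are mutually orthogonal contractive idempotents.

\subsection{Groups}

Our protocol does not respect group actions. For functions of low rank we obtain an equivariant bound by a separate and much shorter argument, which again divides the work between the two sides. Write $B(G)$ for the Fourier--Stieltjes algebra. The \emph{rank} of a function on a group is the dimension of the span of its left translates.

\begin{theorem}[Idempotent theorem in low rank]
\label{thm:group}
Let $G$ be a locally compact group, and let $f\in B(G)$ be a nonzero integer-valued function of rank $r<\infty$ with $\|f\|_{B(G)}\le\gamma$. Then $f$ is a signed sum of at most $\exp(C\gamma\log^2(2r))$ indicators of cosets. These can be taken to be right cosets of one open subgroup and left cosets of another.
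\end{theorem}

\subsection{Proof strategy}

The players maintain a rectangle containing their input, on which $A(x,y)=a+\ip{u_x}{v_y}$ for a real constant $a$. They aim to decrease the potential $\max\|u_x\|^2+\max\|v_y\|^2$, which starts at $2\gamma$. There are four steps.

\begin{enumerate}[label=(\arabic*)]
\item \textbf{Rigidity.} If two independent random vectors are strongly subgaussian and their inner product is nonnegative, then its centred part is much smaller than Boolean values would require. We prove this by observing the two vectors through correlated Gaussian noise and applying Markov's inequality for polynomials (Section~\ref{sec:rigid}).

\item \textbf{Clusters.} Each player greedily removes sets of vectors that share a large component. The directions of these components satisfy a Bessel inequality, and the remaining vectors satisfy a tail bound that we call flatness (Section~\ref{sec:clusters}).

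\item \textbf{Flat rectangles are constant.} Otherwise a four-cycle count gives a dense subrectangle on which flatness contradicts rigidity (Section~\ref{sec:flat}).

\item \textbf{Removing a component.} By the Bessel inequality, Bob's vector correlates with few of Alice's cluster directions. Equality tests either identify her cluster or separate it from those that matter to him. In both cases her component can be removed, at a cost proportional to its squared length (Section~\ref{sec:recursion}).
\end{enumerate}

Section~\ref{sec:matrix} proves Corollary~\ref{cor:partition} and the lower bounds. Section~\ref{sec:group} treats groups, and Section~\ref{sec:comparison} compares our results with earlier ones.

\section{Equality tests and representations}

Throughout, $c$ and $C$ denote positive absolute constants, $\|M\|$ is the operator norm, and $\preceq$ is the positive semidefinite order.

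Sending one bit costs one test. Since the submitted strings are arbitrary, the players may let their later moves depend on anything that both of them know, even if it is not determined by the answers alone. A value of $A$ known to both can be announced with one further test.

\begin{lemma}[Prefix search]
\label{lem:prefix}
Suppose that Alice holds $z\in\{0,1\}^h$. Suppose that Bob holds a set $\mathcal T$ of binary strings of length at most $h$, closed under taking prefixes, with at most $L$ maximal elements, where $L\ge1$. After $O(\log(2L)\log(2h))$ tests, either both know $z$ and that $z\in\mathcal T$, or both know the shortest prefix of $z$ outside $\mathcal T$.
\end{lemma}

\begin{proof}
Bob first says whether $\mathcal T$ is empty, so assume that it is not. Given two strings of length $h$, binary search finds the length of their longest common prefix in $O(\log(2h))$ tests. This also tells Bob the next bit of Alice's string, and hence their lexicographic order.

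Bob pads his maximal elements with zeros and sorts them. With $O(\log(2L))$ comparisons he finds the neighbours of $z$ in this list. One of these neighbours has the longest common prefix with $z$ among all listed strings. Bob now knows this prefix and the next bit of $z$, if there is one. Every prefix of $z$ in $\mathcal T$ is a prefix of it, so he knows the required output. He tells Alice its length and which case occurred.
\end{proof}

\begin{definition}[Representation and potential]
A \emph{representation} of $A$ on a rectangle $X\times Y$ consists of $a\in\R$ and vectors $u_x,v_y\in\R^d$ with $A(x,y)=a+\ip{u_x}{v_y}$ on $X\times Y$. Its \emph{potential} is $\max_x\|u_x\|^2+\max_y\|v_y\|^2$.
\end{definition}

By appending coordinates, we can add a kernel of factorization norm $\eta$ to $\ip{u_x}{v_y}$ while increasing the potential by at most $2\eta$. We call this \emph{absorbing} the kernel.

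\section{Rigidity of subgaussian vectors}
\label{sec:rigid}

A random vector $u$ is \emph{$\sigma^2$-subgaussian} if $\E e^{\ip\theta{u-\E u}}\le e^{\sigma^2\|\theta\|^2/2}$ for all $\theta$. For independent $u$ and $v$ we have
$$
\E\ip{u-\E u}{v-\E v}^2=\tr(\Cov u\,\Cov v),
$$
and this is the quantity we shall bound. In the application, the vectors that are subgaussian differ slightly from those with nonnegative inner product, so we allow two pairs.

Fix $\Gamma\ge2$, $t\ge1$, $a\in\R$ and an integer $k\ge1$. Let $(u,\tilde u)$ and $(v,\tilde v)$ be independent random elements of $\R^d\times\R^d$, with all four vectors of squared norm at most $\Gamma$. Assume that
\begin{enumerate}[label=(H\arabic*)]
\item $a+\ip{\tilde u}{\tilde v}\ge0$ almost surely, and its mean is $\alpha$;
\item $\E|\ip uv-\ip{\tilde u}{\tilde v}|\le(8t\Gamma k)^{-k}$.
\end{enumerate}

\begin{theorem}[Rigidity]
\label{thm:rigid}
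If in addition $u$ and $v$ are $\frac1{2t}$-subgaussian, then
$$
\tr(\Cov u\,\Cov v)\le\frac{4k^4}{t}\big(\alpha+9\Gamma2^{-k}\big)+2\Gamma^22^{-k}.
$$
\end{theorem}

We will take $k$ of order $\log\Gamma$, so the lengths of the vectors enter only through logarithms. The proof uses the observations
$$
z=\sqrt t\,u+\xi,\qquad z'=\sqrt t\,v+\xi',
$$
where $\xi,\xi'$ are independent standard Gaussian vectors. The first lemma says that the uncertainties left by these two observations are nearly orthogonal. The idea is to correlate the two noises. The expected inner product of the two estimates increases with the correlation, and it must stay nonnegative, so it cannot increase quickly.

\begin{lemma}[One observation]
\label{lem:observe}
Under \textup{(H1)} and \textup{(H2)},
$$
\tr\big(\E\Cov(u\mid z)\;\E\Cov(v\mid z')\big)\le\frac{4k^2}t\big(\alpha+9\Gamma2^{-k}\big).
$$
\end{lemma}

\begin{proof}
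The law of $\omega=(u,\tilde u)$ given $z=\zeta$ is its original law reweighted by $\exp(\sqrt t\ip\zeta u-t\|u\|^2/2)$. Hence $\hat u(\zeta)=\E[u\mid z=\zeta]$ is smooth, with derivative $\sqrt t\,\Cov(u\mid z=\zeta)$. Put
$$
F_u(\eta)=\E\,\hat u(\sqrt t\,u+\eta)\qquad(\eta\in\R^d).
$$
Define $F_{\tilde u}$ in the same way, with $\E[\tilde u\mid z=\zeta]$ in place of $\hat u(\zeta)$. Define $F_v$ and $F_{\tilde v}$ using $z'$. For standard Gaussian vectors $\eta,\eta'$ with correlation $\rho$ in each coordinate, set
$$
\psi(\rho)=a+\E\ip{F_u(\eta)}{F_v(\eta')},\qquad
\tilde\psi(\rho)=a+\E\ip{F_{\tilde u}(\eta)}{F_{\tilde v}(\eta')}.
$$
By (H1), $\tilde\psi\ge0$ on $[-1,1]$ and $\tilde\psi(0)=\alpha$. Gaussian integration by parts gives
$$
\psi'(\rho)=\E\tr\big(DF_u(\eta)^{\mathsf T}DF_v(\eta')\big).
$$
Both derivatives are positive semidefinite, so $\psi$ is nondecreasing. Also $\psi'(0)$ is $t$ times the trace in the statement.

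Expanding in Hermite polynomials gives $\psi=a+\sum_{j\ge0}\psi_j\rho^j$ and $\tilde\psi=a+\sum_{j\ge0}\tilde\psi_j\rho^j$. Here $\psi_j$ is the $L^2$ inner product of the degree-$j$ components of $F_u$ and $F_v$. By Cauchy--Schwarz, $\sum|\psi_j|\le\Gamma$ and $\sum|\tilde\psi_j|\le\Gamma$.

We next compare the coefficients with $j\le k$. Let $\omega_0=(u_0,\tilde u_0)$ be a conditionally independent copy of $\omega$ given $z$. Then
$$
\xi_0:=z-\sqrt t\,u_0=\xi+\sqrt t\,(u-u_0)
$$
is a standard Gaussian vector independent of $\omega_0$. For $H$ in the span of the Hermite polynomials of degree exactly $j$, put $m_\omega(H)=\E[H(\xi_0)\mid\omega]$. Then
$$
\E[F_u(\xi_0)H(\xi_0)]=\E[\hat u(z)H(\xi_0)]=\E[uH(\xi_0)]=\E[u\,m_\omega(H)],
$$
and the same holds for $\tilde u$. If $\E H(\xi)^2=1$, then $\E\|\nabla^iH(\xi)\|^2\le j^i$, using the Euclidean norm on tensors. Since $\xi$ is independent of $\omega$ and $\|\xi_0-\xi\|^2\le4t\Gamma$, Taylor's formula gives
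$$
|m_\omega(H)|\le\sum_{i=0}^j\frac{(4t\Gamma k)^{i/2}}{i!}\le e\,(4t\Gamma k)^{k/2}.
$$
This bounds the norm of the linear functional $m_\omega$. The same bound holds for the functional $m'_{\omega'}$ attached to $\omega'=(v,\tilde v)$. Summing over an orthonormal basis of polynomials, we obtain
$$
\psi_j-\tilde\psi_j=\E\big[(\ip uv-\ip{\tilde u}{\tilde v})\ip{m_\omega}{m'_{\omega'}}\big].
$$
By (H2), $|\psi_j-\tilde\psi_j|\le e^22^{-k}$.

Let $P$ be the Taylor polynomial of $\psi$ of degree $k$. On $[-\frac12,0]$, truncation changes $\psi$ and $\tilde\psi$ by at most $\Gamma2^{-k}$, and the two truncations differ by at most $15\cdot2^{-k}$. Nonnegativity of $\tilde\psi$ and monotonicity of $\psi$ therefore give
$$
-(\Gamma+15)2^{-k}\le P\le\psi(0)+\Gamma2^{-k}\le\alpha+(\Gamma+1)2^{-k}
$$
on this interval. So $|P|\le\alpha+9\Gamma2^{-k}$ there. Markov's inequality for polynomials, on an interval of length $\frac12$, gives $\psi'(0)=P'(0)\le4k^2(\alpha+9\Gamma2^{-k})$.
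\end{proof}

The second lemma says that an observation reveals little about a subgaussian vector.

\begin{lemma}[Contraction]
\label{lem:contract}
If $u$ is $\sigma^2$-subgaussian, then $\tr\Cov(\E[u\mid z])\le\sigma^2t\,\tr\Cov u$.
\end{lemma}

\begin{proof}
Let $\Delta(z)$ be the relative entropy of the law of $u$ given $z$ with respect to the law of $u$. The variational formula for entropy gives
$$
\ip\theta{\hat u(z)-\E u}\le\Delta(z)+\sigma^2\|\theta\|^2/2\qquad\text{for all }\theta,
$$
so $\|\hat u(z)-\E u\|^2\le2\sigma^2\Delta(z)$. The mean of $\Delta(z)$ is the mutual information between $u$ and $z$. This is at most the expected relative entropy of $N(\sqrt t\,u,I)$ with respect to $N(\sqrt t\,\E u,I)$, which equals $\frac t2\tr\Cov u$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
Start with $(u^0,\tilde u^0)=(u,\tilde u)$. Let $z_i=\sqrt t\,u^i+\xi_i$, with fresh Gaussian noise, and put
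$$
(u^{i+1},\tilde u^{i+1})=\E[(u^i,\tilde u^i)\mid z_i].
$$
Define $(v^j,\tilde v^j)$ independently in the same way. By Jensen's inequality, conditional expectation preserves the norm bounds, the subgaussian bound, (H1) and (H2). So the hypotheses hold for every pair $(i,j)$, with the same $\alpha$.

Let $\Sigma_i=\Cov u^i$ and $\Sigma'_j=\Cov v^j$. Then $\Sigma_i-\Sigma_{i+1}=\E\Cov(u^i\mid z_i)$, and Lemma~\ref{lem:observe} gives
$$
\tr\big((\Sigma_i-\Sigma_{i+1})(\Sigma'_j-\Sigma'_{j+1})\big)\le\frac{4k^2}t\big(\alpha+9\Gamma2^{-k}\big).
$$
Sum this over $0\le i,j<k$. The left side sums to at least
$$
\tr(\Sigma_0\Sigma'_0)-\tr(\Sigma_k\Sigma'_0)-\tr(\Sigma_0\Sigma'_k).
$$
By Lemma~\ref{lem:contract}, $\tr\Sigma_k$ and $\tr\Sigma'_k$ are at most $\Gamma2^{-k}$. Hence each subtracted term is at most $\Gamma^22^{-k}$.
\end{proof}

\section{Clusters and flat sets}
\label{sec:clusters}

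We now fix the parameters for the proof of Theorem~\ref{thm:main}. Let $C_0\ge1$ be an absolute constant with the following standard property \cite[Sections 2.5 and 2.6]{Ver}. If a random vector $u$ satisfies
\begin{equation}
\label{eq:tail}
\Pr[|\ip eu|\ge s]\le2e^{-s^2/(2\delta)}\qquad\text{for all unit vectors $e$ and all $s\ge0$,}
\end{equation}
then $u$ is $C_0\delta$-subgaussian and $\E\ip eu^2\le C_0\delta$ for all unit $e$. In particular $\|\E u\|^2\le C_0\delta$.

We choose absolute constants in the following order: $c_1$ small, then $c_2\le c_1$ small, then an integer $k_0$ large. Put
$$
\Gamma=3\gamma,\qquad k=\lceil4\log_2\Gamma\rceil+k_0,\qquad \delta_1=c_1k^{-4},\qquad \delta_2=c_2k^{-8},\qquad t_i=\frac1{2C_0\delta_i},
$$
$$
\varepsilon=(8t_2\Gamma k)^{-k},\qquad K=16\Gamma^3(1+\log n)^2\varepsilon^{-2}.
$$
Then $\log K=O(k^2+\log\log n)$. In what follows $\delta$ is either $\delta_1$ or $\delta_2$, and
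$$
\kappa=\frac{2\log(2K)}\delta .
$$
A \emph{scale} is a power of two $N$ with $1\le N\le2Kn$. A \emph{gain} is a number $g=2^j\delta$ with $j\ge0$ an integer. Given vectors $(u_x)_{x\in X}$ and $S\subseteq X$, write
$$
\Sigma_S=\sum_{x\in S}u_xu_x^{\mathsf T},\qquad R_{S,N}=(I+\Sigma_S/N)^{-1}.
$$
The operator $R_{S,N}$ suppresses directions in which the total squared mass is much more than $N$.

\begin{definition}[Flat set]
A set $X_0\subseteq X$ is \emph{$\delta$-flat} if, for every scale $N$, gain $g$ and unit vector $e$,
$$
\big|\{x\in X_0:\ip e{R_{X_0,N}^{1/2}u_x}\ge\sqrt g\}\big|<Ne^{-\kappa g}.
$$
\end{definition}

\begin{lemma}[Cluster decomposition]
\label{lem:cluster}
Any finite family $(u_x)_{x\in X}$ can be partitioned into a $\delta$-flat set $X_0$ and nonempty clusters $S_i$ with the following properties. Each cluster has a type $(N,g)$ and a vector $w_i$ such that
$$
\|w_i\|\le1,\qquad \ip{w_i}{u_x}^2\ge g/4\quad\text{for all }x\in S_i .
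$$
Moreover, for each type,
\begin{equation}
\label{eq:bessel}
\sum_{i\text{ of type }(N,g)}w_iw_i^{\mathsf T}\preceq\frac{e^{\kappa g}}g\,I .
\end{equation}
\end{lemma}

\begin{proof}
Suppose that the set $X'$ of remaining indices is not flat. Let $N$, $g$ and a set $S^*\subseteq X'$ with $|S^*|\ge Ne^{-\kappa g}$ witness this. Write $R=R_{X',N}$ and $b_x=R^{1/2}u_x$. Choose $S\subseteq X'$ to maximize
$$
\Big\|\sum_{x\in S}b_x\Big\|-\tfrac12\sqrt g\,|S| .
$$
The maximum is at least $\frac12\sqrt g\,|S^*|>0$. So $S$ is nonempty, and $b=\sum_{x\in S}b_x$ satisfies
$$
\|b\|^2\ge\tfrac g4(|S|+|S^*|)^2\ge g|S||S^*|.
$$
Put $f=b/\|b\|$ and $w=R^{1/2}f$. Every $x\in S$ has $\ip w{u_x}=\ip f{b_x}\ge\frac12\sqrt g$, since otherwise deleting $x$ would increase the objective. We make $S$ a cluster of type $(N,g)$, remove it, and repeat.

To prove \eqref{eq:bessel}, note that $bb^{\mathsf T}\preceq|S|\sum_{x\in S}b_xb_x^{\mathsf T}$ by Cauchy--Schwarz. Hence
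$$
ww^{\mathsf T}\preceq\frac{R\Sigma_SR}{g|S^*|}\preceq\frac{e^{\kappa g}}g\cdot\frac{R\Sigma_SR}N\preceq\frac{e^{\kappa g}}g\big(R_{X'\setminus S,N}-R_{X',N}\big).
$$
The last step is the inequality $(I-E)^{-1}\succeq I+E$, applied to $E=R^{1/2}\Sigma_SR^{1/2}/N\prec I$. For fixed $N$, the operator $R_{X',N}$ increases at every removal and stays between $0$ and $I$. So these differences sum to at most $I$.
\end{proof}

\section{Flat rectangles are constant}
\label{sec:flat}

Flatness gives useful tail bounds only on sets of the right size. The next lemma finds a dense rectangle whose size is comparable with the square of the operator norm. Its proof uses regularization and four-cycle counting, as in the work of Balla, Hambardzumyan and Tomon \cite{BHT}.

\begin{lemma}[A dense rectangle]
\label{lem:dense}
Let $A$ be a nonzero Boolean matrix with at most $n$ rows and at most $n$ columns, and with $\|A\|_{\gamma_2}\le\Gamma$. Then $A$ has density at least $2^{-10}\Gamma^{-2}$ on some rectangle $S\times T$ satisfying
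$$
\|A\|^2\le4\Gamma^2(1+\log n)^2|S||T| .
$$
\end{lemma}

\begin{proof}
Let $e(S,T)$ count the ones in $S\times T$. Let $\rho$ be the maximum of $e(S,T)/\sqrt{|S||T|}$, attained at $S_0\times T_0$, and put $e_0=e(S_0,T_0)$.

A unit vector with entries $p_1\ge\dots\ge p_n\ge p_{n+1}=0$ equals $\sum_j(p_j-p_{j+1})\1_{[j]}$. We have
$$
\sum_j(p_j-p_{j+1})\sqrt j=\sum_jp_j(\sqrt j-\sqrt{j-1})\le\sqrt{1+\log n}.
$$
Applying this to nonnegative top singular vectors gives $\|A\|\le(1+\log n)\rho$.

In $S_0\times T_0$, at most $|S_0|/16$ rows contain more than $16e_0/|S_0|$ ones. By the choice of $\rho$, these rows contain at most $e_0/4$ ones in total. Delete them, and likewise the columns with more than $16e_0/|T_0|$ ones. The remaining matrix has $e_1\ge e_0/2$ ones. Its singular values satisfy
$$
\sum s_i^2=e_1,\qquad \sum s_i\le\Gamma\sqrt{|S_0||T_0|}\le2\Gamma e_1/\rho .
$$
H\"older's inequality gives $\sum s_i^4\ge e_1\rho^2/(4\Gamma^2)$.

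On the other hand, $\sum s_i^4$ is the sum of $e(S_y,T_x)$ over the ones $(x,y)$, where $S_y$ and $T_x$ are the supports of column $y$ and row $x$ in the remaining matrix. So some such rectangle has at least $\rho^2/(4\Gamma^2)$ ones. Its size lies between $\rho^2/(4\Gamma^2)$ and $256\rho^2$, which gives both claims.
\end{proof}

For the rest of this section, $A(x,y)=a+\ip{u_x}{v_y}$ is a representation of a Boolean matrix on $X_0\times Y_0$. Both sets are nonempty, $\delta$-flat and of size at most $n$, and all vectors have squared norm at most $\Gamma$. Let $W$ be the matrix with entries $\ip{u_x}{v_y}$.

\begin{lemma}[The subgaussian part]
\label{lem:fine}
Let $S\times T\subseteq X_0\times Y_0$ be nonempty with $\|W\|^2\le4\Gamma^2(1+\log n)^2|S||T|$. Let $x\in S$ and $y\in T$ be independent and uniform. There are vectors $u'_x,v'_y$ of squared norm at most $\Gamma$ that satisfy \eqref{eq:tail} and
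$$
\E\big(\ip{u_x}{v_y}-\ip{u'_x}{v'_y}\big)^2\le\varepsilon^2 .
$$
\end{lemma}

\begin{proof}
Choose a scale $N$ with $K|S|\le N\le2K|S|$. Put $R=R_{X_0,N}$ and $u'_x=Ru_x$. Define $v'_y$ in the same way, using $T$ and $Y_0$. For a unit vector $e$ we have $\|R^{1/2}e\|\le1$. So for every gain $g$, flatness gives
$$
\Pr[\ip e{u'_x}\ge\sqrt g]\le2Ke^{-\kappa g}\le e^{-g/\delta}.
$$
If $s^2\ge\delta$, take a gain in $(s^2/2,s^2]$ to obtain \eqref{eq:tail}. If $s^2<\delta$, then \eqref{eq:tail} is trivial. The same argument applies to $v'_y$.

Let $U$ have rows $u_x$ for $x\in X_0$, and let $M=U(NI+U^{\mathsf T}U)^{-1}U^{\mathsf T}$. Then $0\preceq M\preceq I$, and $(I-M)U$ has rows $Ru_x$. Row $x$ of $M$ has squared length
$$
N^{-2}\ip{Ru_x}{\Sigma_{X_0}Ru_x}\le\Gamma/N .
$$
So the rows of $M$ indexed by $S$ form a matrix of Frobenius norm at most $\sqrt{\Gamma/K}$. Let $M'$ be the corresponding matrix for the columns. The error kernel is
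$$
W-(I-M)W(I-M')=MW+(I-M)WM' .
$$
Its restriction to $S\times T$ has Frobenius norm at most $2\|W\|\sqrt{\Gamma/K}\le\varepsilon\sqrt{|S||T|}$.
\end{proof}

\begin{proposition}[Flat rectangles]
\label{prop:flat}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item If $\delta=\delta_1$ and $a\in\{0,1\}$, then $A=a$ on $X_0\times Y_0$.
\item If $\delta=\delta_2$, then $\dist(a,\{0,1\})\le\delta_1/100$.
\end{enumerate}
\end{proposition}

\begin{proof}
First consider any rectangle $S\times T$ as in Lemma~\ref{lem:fine}. On it, let $\alpha$ be the mean of $A$, and let $p(x)$ and $q(y)$ be the row and column means. Put $A^\circ=A-p-q+\alpha$. By orthogonality,
\begin{equation}
\label{eq:anova}
\alpha=\E A^2=\E(A^\circ)^2+\E p^2+\E q^2-\alpha^2 .
\end{equation}
Apply Theorem~\ref{thm:rigid} to the pairs $(u'_x,u_x)$ and $(v'_y,v_y)$, with $t=1/(2C_0\delta)\le t_2$. Since $A^\circ$ is within $\varepsilon$ of $\ip{u'_x-\E u'}{v'_y-\E v'}$ in $L^2$, we obtain
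\begin{equation}
\label{eq:centred}
\E(A^\circ)^2\le16C_0\delta k^4\big(\alpha+9\Gamma2^{-k}\big)+4\Gamma^22^{-k}+2\varepsilon^2 .
\end{equation}
We also have
\begin{equation}
\label{eq:means}
\E\big(p(x)-a-\ip{u'_x}{\E v'}\big)^2\le\varepsilon^2,\qquad \|\E v'\|^2\le C_0\delta,
\end{equation}
and similarly for $q$.

(i) Replacing $A$ by $1-A$ and $u_x$ by $-u_x$ if necessary, assume that $a=0$. Then $W=A$. If $A\ne0$, take $S\times T$ from Lemma~\ref{lem:dense}, so that $\alpha\ge2^{-10}\Gamma^{-2}$. Since $2^{-k}\le2^{-k_0}\Gamma^{-4}$ and $\delta k^4=c_1$, inequality \eqref{eq:centred} gives $\E(A^\circ)^2\le\alpha/10$. By \eqref{eq:tail} and \eqref{eq:means},
$$
\Pr[p>\tfrac14]\le2\exp\Big(-\frac1{128C_0\delta_1^2}\Big)+64\varepsilon^2\le2^{-k}\le\frac\alpha{20}.
$$
As $0\le p\le1$, it follows that $\E p^2\le\alpha/4+\alpha/20$, and likewise for $q$. Now \eqref{eq:anova} gives $\alpha\le0.7\alpha$, a contradiction.

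(ii) Take $S\times T=X_0\times Y_0$. This is allowed because $|W(x,y)|\le\Gamma$. We have $\Gamma^22^{-k}\le2^{-k/2}$ and $k\ge k_0$, so \eqref{eq:centred} gives $\E(A^\circ)^2\le Cc_2k^{-4}$. By \eqref{eq:means}, both $\E(p-a)^2$ and $\E(q-a)^2$ are at most $C\delta_2^2$. Here $C$ depends only on $C_0$. Therefore $|\alpha-a|\le C\delta_2$, and by \eqref{eq:anova},
$$
\alpha(1-\alpha)=\E(A^\circ)^2+\Var p+\Var q\le Cc_2k^{-4}.
$$
Hence $\dist(a,\{0,1\})\le Cc_2k^{-4}$, which is at most $\delta_1/100$ by the choice of $c_2$.
\end{proof}

\section{The recursion}
\label{sec:recursion}

\subsection{One step of the recursion}

Each step passes to a submatrix of $A$. The matrix therefore stays Boolean and its representation stays exact, so there are no rounding errors to accumulate. Write $\kappa_2=2\log(2K)/\delta_2$.

\begin{lemma}[One step]
\label{lem:step}
Suppose that both players know a rectangle containing their input, and a representation of $A$ on it with potential $\Phi\le2\gamma$. They can continue so that one of the following occurs.
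\begin{enumerate}[label=(\alph*)]
\item After $O(1)$ tests, both know $A(x,y)$.
\item For some $g\ge\delta_2$, after $O(\kappa_2g\log\log n)$ tests, both know a subrectangle containing their input and a representation on it with potential at most $\Phi-g/20$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\dist(a,\{0,1\})\le\delta_1/100$, round $a$ to $0$ or $1$, absorb the difference, and take $\delta=\delta_1$. Otherwise leave the representation unchanged and take $\delta=\delta_2$. In either case the potential has increased by at most $\delta/50$, and all vectors have squared norm at most $\Gamma$.

Apply Lemma~\ref{lem:cluster} to the rows and to the columns, using a rule agreed in advance. Each player says whether their input is in the flat set. If both are, Proposition~\ref{prop:flat}(ii) excludes $\delta=\delta_2$, and Proposition~\ref{prop:flat}(i) gives outcome (a).

By symmetry we may now suppose that Alice's row is in a cluster. She sends its type $(N,g)$. Since $g\le4\Gamma$, this takes $O(\log K)$ bits. Keep only the clusters of this type, and name them by distinct strings $i\in\{0,1\}^h$, where $h=\lceil\log_2n\rceil$. Call a string $\omega$ \emph{heavy} for $y$ if
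$$
\sum_{i\text{ extends }\omega}\ip{w_i}{v_y}^2>\frac g{100}.
$$
Heavy strings are closed under taking prefixes. Distinct maximal heavy strings have no common extension, so by \eqref{eq:bessel} there are at most $100\Gamma e^{\kappa g}/g^2$ of them. We have $\kappa g\ge2\log(2K)$ and $\log(\Gamma/\delta^2)=O(\log K)$. Hence Lemma~\ref{lem:prefix}, applied to the name of Alice's cluster, takes $O(\kappa g\log\log n)$ tests.

For $x\in S_i$ put $s_x=\ip{w_i}{u_x}$. Then
\begin{equation}
\label{eq:split}
\ip{u_x}{v_y}=\ip{u_x-s_xw_i}{v_y}+s_x\ip{w_i}{v_y},
\end{equation}
where $\|u_x-s_xw_i\|^2\le\|u_x\|^2-s_x^2$ and $s_x^2\ge g/4$. There are two cases.

\emph{Case A: both players know a prefix $\omega$ of the name that is not heavy for $y$.} Keep the rows whose cluster name extends $\omega$, and the columns for which $\omega$ is not heavy. With new orthonormal vectors $e_i$, define
$$
u^*_x=\Big(u_x-s_xw_i,\ \frac{s_x}{\sqrt2}\,e_i\Big)\quad(x\in S_i),\qquad
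v^*_y=\Big(v_y,\ \sqrt2\sum_{j\text{ extends }\omega}\ip{w_j}{v_y}e_j\Big).
$$
By \eqref{eq:split}, the inner products are unchanged. Also
$$
\|u^*_x\|^2\le\|u_x\|^2-g/8,\qquad \|v^*_y\|^2\le\|v_y\|^2+g/50 .
$$
So the potential falls by at least $g/10$.

\emph{Case B: both players know the name $i$.} Keep only the rows in $S_i$, and put $s'_y=\ip{w_i}{v_y}$. The players round $s_x$ and $s'_y$ towards zero to multiples $\bar s$ and $\bar s'$ of $\delta/(40\sqrt\Gamma)$. They exchange these values using $O(\log K)$ bits, and keep the rows and columns with the same rounded values. On this rectangle,
$$
s_xs'_y-\bar s\bar s'=(s_x-\bar s)s'_y+\bar s(s'_y-\bar s')
$$
has factorization norm at most $\delta/20$. In \eqref{eq:split}, add $\bar s\bar s'$ to the constant $a$ and absorb this error. The potential falls by at least $g/4-\delta/10\ge g/10$.

In both cases the net decrease is at least $g/10-\delta/50\ge g/20$. Since $\kappa\le\kappa_2$, this is outcome (b).
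\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Begin with $a=0$ and a factorization satisfying $\|u_x\|^2,\|v_y\|^2\le\gamma$. Apply Lemma~\ref{lem:step} repeatedly. Potentials are nonnegative, so on every input the values of $g$ sum to at most $40\gamma$. Each is at least $\delta_2$, so outcome (a) eventually occurs. The total number of tests is
$$
O(\gamma\kappa_2\log\log n)=O\big(\gamma k^8(k^2+\log\log n)\log\log n\big).
$$
Since $k=O(\log(2\gamma))$, the theorem follows.
\end{proof}

\section{Matrix consequences and lower bounds}
\label{sec:matrix}

\begin{proof}[Proof of Corollary~\ref{cor:partition}]
Take a protocol with $d=\Deq(A)$ rounds. After any history, at most $2n$ strings can be submitted, so we may assume that they are binary strings of length $h=\lceil\log_2(2n)\rceil$. The inputs with equal strings form an equality kernel. Classify the other inputs by the first position where the strings differ and by Alice's bit there. This splits them into $2h$ equality kernels.

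An entrywise product of equality kernels is an equality kernel. Refining every round in this way therefore partitions the entries into at most $(2h+1)^d$ equality kernels, on each of which $A$ is constant. Keep those on which $A=1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
(a) For $x,y\in\{0,1\}^{\binom m2}$, read $x\oplus y$ as a tournament on $m$ vertices, and let $A(x,y)=1$ if it has a sink. There is at most one sink, and the event that a given vertex is a sink is an equality kernel. Hence $\|A\|_{\gamma_2}\le m$. By \cite{CMS}, the public-coin randomized communication complexity of $A$ is $\Omega(m)$. Random hashing simulates $d$ equality tests with $O(d\log(2d))$ bits, so $\Deq(A)=\Omega(m/\log m)$.

(b) Put $s=m^2$. The rows are the elements $x\in[N]$, the columns are the $s$-element sets $S\subseteq[N]$, and $A(x,S)=\1_S(x)$. Then $\|A\|_{\gamma_2}\le\sqrt s$. Suppose that a protocol has $d<s$ rounds. For each of the fewer than $2^s$ histories, Alice's next string is a function of $x$. Any function on $\ell^2$ points is constant or injective on some $\ell$ of them. So if $N$ is large, there is $U\subseteq[N]$ of size $2s$ on which each of these functions is constant or injective.

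Fix $S\subseteq U$ of size $s$. Define a default history as follows. When Alice's function is constant on $U$, take the answer common to all $x\in U$. When it is injective, take the answer ``unequal''. In each round at most one $x\in U$ departs from this history. Since $d<s$, some $x\in S$ and some $x\in U\setminus S$ both follow it to the end, so the protocol does not compute $A$.
\end{proof}

\section{The regular group action}
\label{sec:group}

We use the reverse Minkowski theorem of Regev and Stephens-Davidowitz \cite[Theorem 1.2]{RS}. It states that if every sublattice of a lattice $\Lambda\subset\R^r$ has determinant at least $1$, then
$$
\sum_{w\in\Lambda}e^{-\pi\tau^2\|w\|^2}\le\tfrac32,\qquad\text{where }\tau=10(\log r+2).
$$
In particular, $\Lambda$ has at most $\frac32e^{\pi\tau^2s}$ vectors of squared norm at most $s$.

\begin{proof}[Proof of Theorem~\ref{thm:group}]
We have $\gamma\ge1$. Write $f(x)=\ip u{\pi(x)v}$, where $\pi$ is a strongly continuous orthogonal representation and $\|u\|^2,\|v\|^2\le2\gamma$. Project $u$ onto the closed span of the orbit of $v$. Then project $v$ onto the closed span of the orbit of the new $u$. This preserves $f$, and both orbits now span the same space, which has dimension $r$.

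The additive group $\Lambda$ generated by the orbit of $u$ has integer inner products with the spanning set $\pi(G)v$. So $\Lambda$ is an invariant lattice of full rank, and $\pi(G)v$ lies in its dual $\Lambda^*$.

Consider the sublattices of $\Lambda$ of least determinant, with $\det\{0\}=1$. The inequality
$$
\det(M\cap M')\det(M+M')\le\det M\det M'
$$
shows that they are closed under sums; see \cite{Gra}. Hence there is a largest one, $\Lambda_1$. It is primitive and invariant. Let $P$ be the orthogonal projection onto its span, which commutes with $\pi$.

Every sublattice of $(I-P)\Lambda$ has determinant $\det M/\det\Lambda_1\ge1$, where $M$ is its preimage in $\Lambda$. Every primitive sublattice $M$ of $\Lambda_1^*$ has determinant $\det(\Lambda_1\cap M^\perp)/\det\Lambda_1\ge1$. So the reverse Minkowski theorem applies to both lattices. They contain the orbits of $(I-P)u$ and $Pv$ respectively. The stabilizers $H_1$ and $H_2$ of these two vectors therefore have index at most $\exp(C\gamma\log^2(2r))$. They are closed and of finite index, so they are open.

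Since $f$ is integer-valued,
$$
f(x)=\big\lfloor\ip{(I-P)u}{\pi(x)v}\big\rfloor+\big\lceil\ip u{\pi(x)Pv}\big\rceil .
$$
The first term is constant on each coset $H_1x$, and the second on each coset $xH_2$. Both are integers of absolute value at most $2\gamma+1$. Expanding them into signed coset indicators proves the theorem.
\end{proof}

\section{A comparison with earlier bounds}
\label{sec:comparison}

\begin{itemize}
\item The decompositions of \cite{BGHJN,Car} have $2^{O(\gamma^4)}$ signed terms, and the earlier one of Goh and Hatami \cite{GH} has $2^{O(\gamma^7)}\log^2n$. The bound in Corollary~\ref{cor:partition} needs no signs, and it is smaller for large $\gamma$ when $\log\log n\le\gamma^{1-c}$. It does not replace the results of \cite{BGHJN,Car}, which are independent of $n$ and allow integer entries.

\item Lovett's method \cite{Lov} gives protocols without an oracle whose cost is linear in $\gamma$ and polylogarithmic in the rank. Rothvoss \cite{Rot} recast its main step using Gaussian rounding. A logarithmic dependence on the rank is needed there even for the identity matrix. Theorem~\ref{thm:main} shows that with equality tests a doubly logarithmic dependence on the size suffices.

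\item Several of our tools have familiar sources. Observing a vector through Gaussian noise is Eldan's stochastic localization \cite{Eld}. Extremal polynomials were used for almost idempotent measures by M\'ela \cite{Mela}. The telescoping in Lemma~\ref{lem:cluster} is related to the analysis of online ridge leverage scores in \cite{CMP}. The sublattice $\Lambda_1$ in Section~\ref{sec:group} belongs to the canonical filtration studied in \cite{Gra}.

\item For groups, Theorem~\ref{thm:group} improves Carenini's bound when $\log r=o(\gamma^{3/2})$. It gives $\exp(\gamma^{1+o(1)})$ cosets when $\log r=\gamma^{o(1)}$. We have not proved this bound without a hypothesis on the rank. Intervals in $\Z$ show that its exponent would be best possible; see also \cite{GS}. The obstacle to using our protocol is that its clusters, and the names given to them, need not be invariant under the group.
\end{itemize}

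\end{document}
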